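\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\af}{\mathsf a}
\newcommand{\Rat}{\mathbf{Rat}^{\boldsymbol\mu}_d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[Transversality for infinitely many critical relations]{Transversality for infinitely many critical relations: a priori bounds imply hyperbolicity of renormalisation}
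\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that unbranched a priori bounds make renormalisation uniformly hyperbolic. The combinatorics may be complex and unbounded, the number and orders of the critical points are arbitrary, and the bounds are needed only along a subsequence of levels. We also show that such critical orbits unfold transversally, at an exponential rate, in the space of rational maps.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we study transversality for critical points which satisfy an infinite sequence of approximate relations. Suppose that, on arbitrarily small scales, critical points $c_1,\dots,c_k$ of a holomorphic map return near one another, and that the returns form polynomial-like maps $f_0,f_1,\dots$. A perturbation $X$ of $f_0$ induces perturbations $X_n$ of $f_n$. The vectors tangent to the hybrid class are called \emph{horizontal}. They form a subspace of codimension $k$, and we write $|X|_v$ for a seminorm comparable to the distance from that subspace.

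Assume that the maps $f_n$ have unbranched a priori bounds. In Theorem~\ref{thm:main} we show that there are $C>0$ and $\theta\in(0,1)$ such that
\begin{equation}\label{eq:intro}
|X_n|_v\ge C^{-1}\theta^{-n}|X|_v,\qquad \|X_n\|\le C|X_n|_v+C\theta^n\|X\| .
\end{equation}
So horizontal vectors are contracted, while all other vectors are expanded and end up at a definite angle from the horizontal space. Thus renormalisation is uniformly hyperbolic with $k$ unstable directions. The constants depend only on the bounds and on the orders of the critical points. Nothing is assumed about what happens between $f_n$ and $f_{n+1}$; in particular, one may skip levels at which bounds fail, as they do for satellite combinatorics of unbounded period \cite{BLOT}. In Theorem~\ref{thm:rat} we show that all $k$ unstable directions are realised by rational maps, whatever the remaining critical points do.

Finitely many critical relations of a rational map unfold transversally, flexible Latt\`es maps apart, by Levin, Shen and van Strien \cite{LSS}; see also Epstein \cite{Ep}. Critical orbits satisfying a summability condition are treated in \cite{Le,Ast}. No summability is available in our setting.

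For quadratic-like maps with bounded combinatorics and a priori bounds, hyperbolicity is due to Sullivan, McMullen and Lyubich \cite{Su,McM2,Ly1}; see the survey \cite{Du}. Lyubich \cite{Ly2} extended it to all real quadratic combinatorics. His proof of expansion uses the Small Orbits Theorem and combinatorial rigidity. Avila and Lyubich \cite{AL} proved the horizontal contraction for unicritical maps which are real or have beau bounds. With several critical points, Smania \cite{Sm2} proved hyperbolicity for real maps of bounded type. He raised the question of unbounded combinatorics, and singled out the transversal directions as the main difficulty. The corresponding horseshoe was constructed by Wang \cite{Wa}.

Our theorem needs neither real symmetry, nor rigidity, nor beau bounds. Complex quadratic combinatorics for which a priori bounds are known can be found in \cite{Ka,KL,KL4,DL,KKL}. For real maps they always hold \cite{Sh,CST}, and Section~\ref{sec:real} answers Smania's question on hyperbolicity.

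The starting point is the argument of \cite{LSS}, in which failure of transversality produces a quadratic differential with $f_*\Phi=\Phi$. Here we prove the quantitative statement
\[
\int_{S}|\Phi|\le C\int|\Phi-f_*\Phi|,
\]
where $S$ is an annulus around any small Julia set. Moreover, the constant is small for all but a bounded number of levels (Theorem~\ref{thm:key}). Both inequalities in \eqref{eq:intro} follow by duality. The cancellation of quadratic differentials under push-forward is Thurston's idea \cite{DH2}. The horizontal and vertical spaces come from \cite{Ly1}, the infinitesimal pullback argument from \cite{ALM}, and the proof of Lemma~\ref{lem:dense} from \cite{McM1}. A linear approach to hyperbolicity, for bounded combinatorics, was developed by Smania \cite{Sm1,Sm2}.

We do not prove any new a priori bounds. Nor do we prove that infinitely renormalisable real multimodal maps have measure zero, which would require distortion estimates in parameter space in addition to \eqref{eq:intro}.

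\section{Towers and their tangent spaces}

Fix $\mathbf d=(d_1,\dots,d_k)$ with $d_i\ge2$, and $\Gamma>1$. Unless stated otherwise, constants $C,c,L>0$ depend only on $\mathbf d$ and $\Gamma$.

\subsection{Towers}
We work on the disjoint union of $k$ copies of $\C$, called \emph{sheets}. A \emph{polynomial-like map of type $\mathbf d$} is a holomorphic map $f\colon V^1\to V^0$ with the following properties. The sets $V^1,V^0$ meet the $i$-th sheet in Jordan domains $V_i^1\Subset V_i^0$. For some cyclic permutation $\pi$, the map $f\colon V_i^1\to V^0_{\pi(i)}$ is proper of degree $d_i$, and its only critical point is $0$. The critical orbits do not escape. Put $V^j=f^{-j}(V^0)$ and $K=\bigcap V^j$, and let $\Lambda$ be the closure of the union of the orbits of the critical points.

We call $f$ \emph{bounded} if, after a linear rescaling of each sheet,
\[
\D_{1/\Gamma}\subset V_i^1,\qquad V_i^0\subset\D_\Gamma,\qquad \dist(V_i^1,\partial V_i^0)\ge1/\Gamma .
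\]
These are \emph{the coordinates of $f$}. Up to shrinking the domains, boundedness is equivalent to a lower bound on the moduli. We use the following standard facts, see \cite[Chapter 5]{McM1}.
\begin{itemize}
\item Each component of $V^{j+1}$ has bounded hyperbolic diameter in $V^j$, and $\dist(V^{j+1},\partial V^j)\ge c_j>0$.
\item Any sequence of bounded maps has a subsequence converging to a polynomial-like map $G$, whose domains are simply connected. Put $\Omega=V^0(G)\setminus K(G)$, a union of $k$ annuli. Each compact subset of $\Omega$ eventually lies in $V^0\setminus K$. For each $j$, the sets $V^1\setminus V^j$ eventually lie in a fixed compact subset of $\Omega$.
\end{itemize}

A \emph{renormalisation} of $f$ is a polynomial-like map $g$ of the same type, with the same critical points, such that $g=f^{p_i}$ on $V_i^1(g)$. Its \emph{period} is $p=\sum p_i$. Its \emph{discs} are the sets $f^j(V_i^1(g))$, $1\le j\le p_i$. We denote them by $W^0_\iota$, with $\iota\in\Z/p$ in the dynamical order, and call $\iota$ \emph{critical} if $j=p_i$. Each disc has a conformal chart $\psi_\iota\colon V^0_{\pi(i)}(g)\to W_\iota^0$, inverse to $f^{p_i-j}$. Put
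\[
W^u_\iota=\psi_\iota(V^u(g)),\qquad K_\iota=\psi_\iota(K(g)),\qquad \delta_\iota=\diam W_\iota^1 .
\]
If $\iota$ is critical then $f^{-1}(W^u_{\iota+1})=W_\iota^{u+1}$. Otherwise $f\colon W^u_\iota\to W^u_{\iota+1}$ is conformal, and we call the other components of $f^{-1}(W^u_{\iota+1})$ the \emph{siblings} of $W^u_\iota$.

We say that $g$ is \emph{unbranched} if $\Lambda$ is a disjoint union of compact \emph{pieces} $\Lambda_\iota\subset K_\iota$ with $f(\Lambda_\iota)\subset\Lambda_{\iota+1}$ and $\Lambda\cap W^0_\iota=\Lambda_\iota$. The discs may overlap, and the sets $K_\iota$ may touch. Renormalisations of a rational or real analytic map at $k$ chosen critical points are defined in the same way, with $\Lambda$ the closure of the orbits of these points.

\begin{lemma}\label{lem:geom}
Let $g$ be bounded and unbranched. Then $\psi_\iota$ has bounded distortion on $V^1(g)$, and $\dist(W_\iota^{u+1},\partial W^u_\iota)\ge c_u\delta_\iota$. If $W^1_\iota$ meets $W^1_\kappa$ then $\delta_\iota\le C\delta_\kappa$. Each $W_\iota^1$ meets at most $L$ of the sets $W_\kappa^1$.
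\end{lemma}
\begin{proof}
The first sentence is the Koebe theorem. For $\kappa\ne\iota$, the set $W^1_\kappa$ contains points of $\Lambda_\kappa$, and these lie outside $W^0_\iota$. This gives the second. So the discs meeting $W^1_\iota$ have comparable sizes, and contain $c\delta_\iota$-separated points of a ball of radius $C\delta_\iota$.
\end{proof}

If $f$ has unbranched renormalisations of arbitrarily large period, then $\Lambda$ contains no periodic point. In particular no critical orbit is attracted to a cycle. It follows that every bounded renormalisation $g$ satisfies, on each sheet and in its own coordinates,
\begin{equation}\label{eq:two}
|g^k(0)|\ge c .
\end{equation}

\begin{definition}\label{def:tower}
A \emph{tower} is a sequence $(f_n)$ of bounded maps, indexed by $n\ge0$ or by $n\in\Z$, with the following properties.
\begin{enumerate}
\item For $m<n$, $f_n$ is a renormalisation of $f_m$ of period greater than $k$.
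\item For $m\le n$, regard $f_n$ and $f_{n+1}$ as renormalisations of $f_m$. Then each disc of $f_{n+1}$ lies in some $W^4_\iota$ of $f_n$, and is disjoint from $W_\kappa^0$ for all $\kappa\neq\iota$.
\end{enumerate}
(For $m=n$ the discs of $f_n$ are the components of $V^0(f_n)$.)
\end{definition}

Condition (2) is only a normalisation:

\begin{lemma}\label{lem:tower}
Let $g_1,g_2,\dots$ be bounded unbranched renormalisations of a map, with increasing periods, each partition of $\Lambda$ refining the previous one. There is $N=N(\mathbf d,\Gamma)$ such that the restrictions $g_n\colon V^2\to V^1$, along any sequence of indices with gaps at least $N$, form a tower (for a larger $\Gamma$).
\end{lemma}
\begin{proof}
By \eqref{eq:two}, $\delta_\iota$ is comparable to $\diam\Lambda_\iota$. Consider nested pieces $\Lambda^n\supset\dots\supset\Lambda^{n+N}$. Each $\Lambda^j$ contains a point at distance at least $c\diam\Lambda^{j+1}$ from $\Lambda^{j+1}$. These $N$ points are $c\diam\Lambda^{n+N}$-separated, so $\diam\Lambda^{n+N}\le CN^{-1/2}\diam\Lambda^n$. For large $N$, a set $W^1_{\iota'}$ of level $n+N$ therefore lies in some $W^5_\iota$ of level $n$. If it met $W^1_\kappa$ with $\kappa\ne\iota$, then $\delta_\kappa$ would be comparable to $\delta_\iota$. This contradicts $\dist(\Lambda_\iota,W^1_\kappa)\ge c\delta_\kappa$.
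\end{proof}

From now on $(f_n)$ is a tower, $f=f_0$, and $V^j_n=V^j(f_n)$. We put $V=V_0^2$ and $U=V_0^3$, and mostly regard $f$ as a map $U\to V$. Let $P_n$ be the union of the sets $K_{\iota'}$ of level $n+1$. This set is compact and forward invariant, and $\Lambda\subset P_{n+1}\subset P_n$. For the discs of level $n$, the sets $P_\iota=P_n\cap W^0_\iota$ are disjoint and satisfy $P_\iota\subset K_\iota$ and $f(P_\iota)\subset P_{\iota+1}$. In particular $f_n$ is unbranched. Each level adds an annulus of definite modulus, so the discs shrink to points and $\Lambda$ is totally disconnected.

\subsection{Quadratic differentials and vector fields}
We identify a quadratic differential $\Phi(z)dz^2$ with $\Phi$, and write $\|\Phi\|_1=\int_V|\Phi|$. Put
\[
f_*\Phi(z)=\sum_{z'\in U,\ f(z')=z}\frac{\Phi(z')}{f'(z')^2},
\]
and define $f_*|\Phi|$ by taking absolute values termwise. A univalent map $b$ pulls back $\Phi$ to $b^*\Phi=(\Phi\circ b)\,b'^2$. For a vector field $\alpha$ and a Beltrami coefficient $\mu$ we put $f^*\alpha=(\alpha\circ f)/f'$ and $f^*\mu=(\mu\circ f)\overline{f'}/f'$. If these vanish off $V$, we extend their pullbacks by zero off $U$. Then $\int\mu\,f_*\Phi=\int\Phi\,f^*\mu$.

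For $P=\Lambda$ or $P=P_n$, let $\A(P)$ be the space of $\Phi\in L^1(V)$ which are holomorphic on $V\setminus P$. It is preserved by $f_*$. Let $H$ be the subspace of those $\Phi$ which are holomorphic on $V$.

\begin{lemma}\label{lem:dense}
If $\mu\in L^\infty(V)$ and $f^*\mu=\mu$, then $\mu=0$. Consequently $(1-f_*)\A(P)$ is dense in $\A(P)$.
\end{lemma}
\begin{proof}
Such a $\mu$ is supported on $K$. Since $\Lambda$ is totally disconnected and has no periodic points, straightening \cite{DH1} and the classification of Fatou components show that $K$ has empty interior. Hence almost every orbit in $K$ converges to $\Lambda$ \cite[Theorem 3.9]{McM1}. Suppose $\mu\neq0$, and let $x$ be a Lebesgue point with such an orbit and with $\mu(x)\ne0$.

The orbit of $x$ eventually follows the discs of level $n$, so it enters $K(f_n)$. Pull back the corresponding component of $V_n^0$ from the first such moment to $x$. This pullback is univalent, because a ramified one would pass through $V_n^1$ and give an earlier visit to $K(f_n)$. Since $K$ has empty interior, the derivatives of these inverse branches, taken from the coordinates of $f_n$, tend to $0$. So along a subsequence $f_n\to G$, and on one sheet $\mu$ converges in measure near $0$ to $\mu(x)\overline{h'}/h'$ with $h$ univalent. This limit is continuous, non-zero and $G^k$-invariant near $0$. That is impossible at a critical point of $G^k$.

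If $\mu\in L^\infty$ annihilates $(1-f_*)\A(P)$, then all $(f^j)^*\mu$ define the same functional on $\A(P)$. A weak$^*$ limit of their averages is invariant, so this functional is zero.
\end{proof}

A continuous vector field $\alpha$ is \emph{quasiconformal} if $\db\alpha\in L^\infty$. It then has modulus of continuity $O(t\log(1/t))$. So if $\alpha$ vanishes at the critical values, then $f^*\alpha$ is quasiconformal near the critical points and vanishes there. We call $\alpha$ \emph{admissible} if, in addition, $\db\alpha$ vanishes off $V$ and $\alpha(\infty)=0$. For such $\alpha$ put
\[
\langle\Phi,\alpha\rangle=-\frac1\pi\int_V\Phi\,\db\alpha,\qquad\text{so that}\qquad \Big\langle\frac1{\cdot-z},\alpha\Big\rangle=\alpha(z).
\]
If $\alpha$ has compact support in $V$, then $\langle e,\alpha\rangle=0$ for $e\in H$. If $\af$ is the affine field which agrees with $\alpha$ at $0$ and at $x$, then
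\begin{equation}\label{eq:zyg}
\alpha(z)-\af(z)=\langle q_{x,z},\alpha\rangle,\qquad q_{x,z}(\zeta)=\frac{z(z-x)}{\zeta(\zeta-x)(\zeta-z)} .
\end{equation}
We apply this on each sheet with $x=f_n^k(0)$ and $z\in V_n^0$. By \eqref{eq:two}, in the coordinates of $f_n$ we then have $\|q_{x,z}\|_1\le C$.

\subsection{Horizontal and vertical directions}
A \emph{tangent vector} at $f$ is a vector field $X=w/f'$, where $w$ is bounded and holomorphic on $V$, and $w(z)=w(0)+O(z^{d_i-1})$ on the $i$-th sheet. These $w$ are the derivatives of deformations which keep the orders of the critical points. Put $\|X\|_0=\sup_V|w|$. Let $T(f)$ be the quotient by the vectors $\af-f^*\af$, with $\af$ affine on each sheet, and let $\|X\|$ be the quotient norm. The same definitions apply to each $f_n$, in its own coordinates. By the chain rule, the derivative of renormalisation is
\[
X\longmapsto X_n=\sum_{0\le j<p_i}(f^j)^*X\qquad\text{on the $i$-th sheet of }V_n^2 .
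\]
We call $X$ \emph{horizontal} if $X=\alpha-f^*\alpha$ near $K$ for a quasiconformal vector field $\alpha$. Then $X_n=\alpha-f_n^*\alpha$ is horizontal too. Let $E^h(f)$ be the space of horizontal vectors.

Choose a Lipschitz function $\chi$ with compact support in $V$, equal to $1$ on $U$, and with $|\nabla\chi|\le C$. For $\Phi$ holomorphic on $V\setminus K$ put
\[
\lambda_X(\Phi)=-\frac1\pi\int\Phi X\,\db\chi=\frac1{2\pi i}\oint\Phi X\,dz ,
\]
where the contour goes once around each component of $K$. Let $\beta_X$ be the admissible vector field with $\db\beta_X=\sum_{j\ge0}(f^j)^*(X\db\chi)$. The terms have disjoint supports, so
\begin{equation}\label{eq:beta}
\|\db\beta_X\|_\infty\le C\|X\|_0,\qquad \langle\Phi-f_*\Phi,\beta_X\rangle=\lambda_X(\Phi).
\end{equation}
Define
\[
|X|_v=\sup\{|\langle e,\beta_X\rangle|: e\in H,\ \|e\|_1\le1\},\qquad X^v=\chi X-\beta_X+f^*\beta_X .
\]
Let $H_0$ be the space of $\phi\in H$ with $\Res_0(\phi/f')=0$ on each sheet. These are the $\phi\in H$ for which $f_*\phi\in H$.

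\begin{prop}\label{prop:split}
The field $X^v$ is a tangent vector, $X-X^v=\beta_X-f^*\beta_X$ on $U$, and $\|X^v\|_0\le C|X|_v\le C^2\|X\|$. The vector $X$ is horizontal if and only if $|X|_v=0$. The pairing $\langle e,\beta_X\rangle$ puts $T(f)/E^h(f)$ in duality with $H/(1-f_*)H_0$, and both spaces have dimension $k$.
\end{prop}
\begin{proof}
The formula for $X^v$ makes sense on $V_0^1$. There $\db X^v=0$ off the critical points, and at these $X^v$ is a multiple of $1/f'$ plus a bounded field. For $z\notin V$ we have $1/(\cdot-z)\in H$, so $|\beta_X(z)|\le C|X|_v$. Hence $|f'X^v|\le C|X|_v$ on $\partial V$, and therefore on $V$. In particular $|X|_v=0$ implies that $X$ is horizontal.

Conversely, let $X=\alpha-f^*\alpha$ near $K$. We may take $\alpha$ with compact support in $V$. Then $\chi X-\alpha+f^*\alpha$ has compact support in $V\setminus K$. By Stokes' theorem and \eqref{eq:beta}, $\langle\Phi-f_*\Phi,\beta_X-\alpha\rangle=0$ for all $\Phi\in\A(\Lambda)$. Lemma~\ref{lem:dense} gives $\langle e,\beta_X\rangle=\langle e,\alpha\rangle=0$ for $e\in H$. So $|X|_v=0$. Together with \eqref{eq:beta}, this also shows $|X|_v\le C\|X\|$.

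The operator $f_*\colon H_0\to H$ is compact, and $\|f_*\phi\|_1<\|\phi\|_1$ for $\phi\neq0$. So $(1-f_*)H_0$ is closed and has the same codimension $k$ as $H_0$. It is annihilated by every $\beta_X$, because $\lambda_X$ vanishes on $H_0$. Suppose that $e\in H$ is annihilated by every $\beta_X$. The series $\Phi=\sum_jf_*^je$ converges in $L^1(V\setminus V^u_0)$ for each $u$, since an orbit spends at most $u$ steps in that set. We have $\lambda_X(\Phi)=\langle e,\beta_X\rangle=0$ for all $X$. Taking $X=z^j$, $j\geq0$, shows that $\Phi$ extends holomorphically across $K$. Taking $X=1/f'$ shows that $\Phi\in H_0$. So $e\in(1-f_*)H_0$.
\end{proof}

\section{Transversality results for towers}

\begin{theorem}\label{thm:main}
There are $C>0$ and $\theta\in(0,1)$, depending only on $\mathbf d$ and $\Gamma$, such that the following holds for every tower, every $X\in T(f_0)$ and every $n\ge0$.
\begin{enumerate}
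\item $|X_n|_v\ge C^{-1}\theta^{-n}|X|_v$.
\item If $X$ is horizontal, then $\|X_n\|\le C\theta^n\|X\|$.
\item $\|X_n\|\le C|X_n|_v+C\theta^n\|X\|$.
\end{enumerate}
\end{theorem}

\begin{coro}\label{cor:hyp}
Along a two-sided tower there is an invariant splitting $T(f_n)=E^h(f_n)\oplus E^u_n$ with $\dim E^u_n=k$. The projections are uniformly bounded, $E^h$ is uniformly contracted, and $E^u$ is uniformly expanded.
\end{coro}
\begin{proof}
By (1), renormalisation induces isomorphisms between the $k$-dimensional spaces $T(f_n)/E^h(f_n)$. Fix a class $\xi$ at level $0$. Let $Y^m$ be a representative of its preimage at level $-m$ with $\|Y^m\|\le C|Y^m|_v$. By (1) and (3), the images of $Y^m$ at levels $-m,\dots,0$ have norm at most $C|\xi|_v$. For $m'>m$, the images of $Y^{m'}$ and $Y^m$ at level $-m$ differ by a horizontal vector. By (2), their images at level $0$ differ by $O(\theta^m)$. So these converge, and for the same reason the limit does not depend on the choices. The limits form $E_0^u$. These spaces are invariant, and $\|Y\|\le C|Y|_v$ on them.
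\end{proof}

\begin{coro}\label{cor:conv}
Suppose that $\tilde f$ is quasiconformally conjugate to $f_0$ near $K$. Normalise the corresponding renormalisations by $f_n^k(0)=\tilde f_n^k(0)=1$ on each sheet. Then $f_n-\tilde f_n\to0$ exponentially fast on a fixed neighbourhood of the critical points.
\end{coro}
\begin{proof}
Discarding finitely many levels, we may assume that the conjugacy is defined on all the sheets and that its Beltrami coefficient $\mu$ is invariant on $V^1_0$. Let $h_t$ solve the Beltrami equation for $t\mu$, $0\le t\le1$, and fix the critical points. By quasisymmetry, the maps $h_tf_nh_t^{-1}$ form towers with a common bound. Their $t$-derivatives are horizontal, and are bounded at level $0$. By (2) they have norm $O(\theta^n)$ at level $n$. By \eqref{eq:two}, the representative which respects our normalisation has comparable norm. Now integrate in $t$.
\end{proof}

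Let $\Rat$ be the space of rational maps of degree $d\geq 2$ having $\nu$ critical points with multiplicities $\boldsymbol\mu=(\mu_1,\dots,\mu_\nu)$. By \cite[Theorem 2.1]{LSS}, it is a manifold of dimension $\nu+3$ on which the critical values define a map of rank $\nu$.

\begin{theorem}\label{thm:rat}
Let $F\in\Rat$, and let $(f_n)$ be a tower such that $f_0$ is an unbranched renormalisation of $F$ at $k$ of its critical points. Then for each $n$ the derivative of renormalisation
\[
T_F\Rat\longrightarrow T(f_n)/E^h(f_n)
\]
has rank $k$. Its $k$ singular values are at least $c_F\theta^{-n}$, where $c_F>0$ does not depend on $n$.
\end{theorem}

\subsection{An estimate for quadratic differentials}
Let $\Phi\in L^1(V)$ and put
\[
e=\Phi-f_*\Phi,\qquad \sigma=f_*|\Phi|+|e|-|\Phi| .
\]
The function $\sigma$ measures cancellation. It is non-negative, and $\int_V\sigma\le\|e\|_1$. For the discs of level $n\ge1$ define
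\[
S_\iota=W^1_\iota\setminus W^4_\iota,\qquad \mathcal S_n=\bigcup_\iota S_\iota,\qquad M_n(\Phi)=\max_\iota\int_{S_\iota}|\Phi| .
\]
We call the sets $S_\iota$ \emph{shells}. Theorems~\ref{thm:main} and \ref{thm:rat} will follow from

\begin{theorem}\label{thm:key}
For each $\eta>0$ there is $C_\eta=C_\eta(\mathbf d,\Gamma)$ such that, for every tower, every $n\ge1$ and every $\Phi\in\A(P_n)$,
\[
M_n(\Phi)\le\eta\|e\|_1+C_\eta\int_{\mathcal S_n}(\sigma+|e|).
\]
\end{theorem}

By Definition~\ref{def:tower}(2), the sets $\mathcal S_n$ are pairwise disjoint. So the integrals on the right add up to at most $2\|e\|_1$. We obtain
\begin{equation}\label{eq:poin}
M_n(\Phi)\le C\|\Phi-f_*\Phi\|_1\qquad(\Phi\in\A(P_n)),
\end{equation}
and for each $\eta>0$ there is $N=N(\eta)$ such that
\begin{equation}\label{eq:pigeon}
\min_{1\le n\le N}M_n(\Phi)\le\eta\|\Phi-f_*\Phi\|_1\qquad(\Phi\in\A(P_N)).
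\end{equation}

\section{Theorems~\ref{thm:main} and \ref{thm:rat} follow from Theorem~\ref{thm:key}}

\begin{lemma}\label{lem:transfer}
Suppose that, for each $n\ge1$, we have $X_n=\gamma_n-f_n^*\gamma_n+\Delta_n$ near $K(f_n)$, with $\gamma_n$ quasiconformal and $\Delta_n$ a tangent vector at $f_n$. Then there are quasiconformal fields $\alpha^n$, with compact support in $V$, such that:
\begin{enumerate}
\item[(a)] $\alpha^n=\gamma_n$ and $X=\alpha^n-f^*\alpha^n+\Delta_n$ near the critical sets $P_\iota$ of level $n$, and $X=\alpha^n-f^*\alpha^n$ near the other ones;
\item[(b)] $|\langle q,\beta_X-\alpha^n\rangle|\le C\|\Delta_n\|_0\|q\|_1$ for all $q\in\A(P_n)$;
\item[(c)] for each $q\in\A(P_{N(\eta)})$ there is $1\le n\le N(\eta)$ such that
\[
|\langle q,\beta_X-\alpha^n\rangle|\le C\eta\|\Delta_n\|_0\|q\|_1 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\alpha^n=\gamma_n$ near the critical sets $P_\iota$. Going backwards along the cycle, put $\alpha^n=X+f^*\alpha^n$ near the others. Extend $\alpha^n$ by a cut-off. Near a critical $P_\iota$ we get $X+f^*\alpha^n=X_n+f_n^*\gamma_n=\gamma_n+\Delta_n$, which is (a).

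Let $\chi_n$ be the cut-off function of $f_n$. By (a), the field $\chi X-\chi_n\Delta_n-\alpha^n+f^*\alpha^n$ has compact support in $V\setminus P_n$. So for $\Phi\in\A(P_n)$, Stokes' theorem and \eqref{eq:beta} give
\[
|\langle\Phi-f_*\Phi,\beta_X-\alpha^n\rangle|=|\lambda_{\Delta_n}(\Phi)|\le C\|\Delta_n\|_0M_n(\Phi).
\]
By Lemma~\ref{lem:dense} we can let $\Phi-f_*\Phi$ tend to $q$. Then \eqref{eq:poin} gives (b), and \eqref{eq:pigeon} gives (c).
\end{proof}

\subsection{Expansion}
Take $\gamma_n=\beta_{X_n}$ and $\Delta_n=(X_n)^v$, so that $\|\Delta_n\|_0\le C|X_n|_v$. For $q\in H$ we have $\langle q,\alpha^n\rangle=0$. So (b) gives $|X|_v\le C|X_n|_v$. Starting the tower at level $m$, we get $|X_m|_v\le C|X_n|_v$ for all $m\le n$. Now (c) gives, with $N=N(\eta)$,
\[
|X|_v\le C\eta\max_{n\le N}|X_n|_v\le C^2\eta|X_N|_v .
\]
Choose $\eta$ with $C^2\eta\le1/2$ and iterate. This proves Theorem~\ref{thm:main}(1).

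\subsection{Contraction}
Let $X$ be horizontal with $\|X\|_0\le1$, and put $\beta=\beta_X$. Then $X^v=0$, so $X_n=\beta-f_n^*\beta$ on $V_n^1$. Let $\af_n$ be the affine field which agrees with $\beta$ at $0$ and $f_n^k(0)$ on each sheet. By \eqref{eq:zyg}, $|\beta-\af_n|\le C$ on $V^0_n$, in the coordinates of $f_n$. Hence $\Delta_n=X_n-\af_n+f_n^*\af_n$ satisfies $\|\Delta_n\|_0\le C$. In particular $\|X_n\|\le C$.

Apply Lemma~\ref{lem:transfer} with $\gamma_n=\af_n$. Let $m=N(\eta)+1$ and $q=q_{x,z}$, with $x=f_m^k(0)$ and $z\in K(f_m)$. Then $q\in\A(P_{m-1})$. For $n<m$ the field $\alpha^n$ agrees with one affine field at all the poles of $q$, so $\langle q,\alpha^n\rangle=0$. By (c) and \eqref{eq:zyg}, $|\beta-\af_m|\le C\eta$ on $K(f_m)$.

Consider the holomorphic function
\[
f_m'\Delta_m=f_m'\cdot(\beta-\af_m)-(\beta-\af_m)\circ f_m .
\]
It is $O(\eta)$ on $K(f_m)$ and $O(1)$ on a definite neighbourhood of $V^2_m$. On each sheet, $K(f_m)$ is a continuum of definite diameter. The two-constants theorem gives $\|X_m\|\le C\eta^c$, which is at most $1/2$ for small $\eta$. Iterating, we obtain Theorem~\ref{thm:main}(2).

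\subsection{The angle}
We first prove that
\begin{equation}\label{eq:cone}
\|X_n\|\le CZ,\qquad\text{where } Z=|X_n|_v+\|X\|_0 .
\end{equation}
Let $\Delta=(X_n)^v$, and let $\alpha=\alpha^n$ be the field used in the proof of expansion. By (b) and \eqref{eq:beta}, $|\langle q,\alpha\rangle|\le CZ\|q\|_1$ on $\A(P_n)$. The Hahn--Banach theorem gives an admissible field $\alpha_0$ which defines the same functional and has $\|\db\alpha_0\|_\infty\le CZ$. Taking $q=1/(\cdot-z)$ shows that $\alpha_0=\alpha$ on $P_n$ and that $\alpha_0=0$ off $V$.

Let $\chi'$ be a cut-off function supported in $V_n^{k+1}$ and equal to $1$ on $V_n^{k+2}$, with bounded gradient in the coordinates of $f_n$. Define
\[
\alpha_{j+1}=f^*\alpha_j+\chi X-\chi'\Delta .
\]
By (a), $\alpha_{j+1}-\alpha=f^*(\alpha_j-\alpha)$ near $P_n$. By induction, each $\alpha_j$ is admissible, vanishes off $V$, and equals $\alpha$ on $P_n$. Moreover
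\[
\db\alpha_j=(f^j)^*\db\alpha_0+\sum_{u<j}(f^u)^*(X\db\chi-\Delta\db\chi').
\]
An orbit meets $V\setminus U$ at most once. The first $p$ images of a component of $V_n^{k+1}$ lie in sets $W^1_\iota$ with distinct indices. So, by Lemma~\ref{lem:geom}, an orbit meets $V_n^{k+1}$ at most $kL$ times in $p$ consecutive steps. Hence $\|\db\alpha_j\|_\infty\le CZ$ for $j\le p$.

On the $i$-th sheet of $V_n^2$ we have
\[
X_n=\alpha_{p_i}-f_n^*\alpha_0+\sum_{u<p_i}(f^u)^*(\chi'\Delta).
\]
The term $u=0$ of the sum has $\|\cdot\|_0$-norm at most $CZ$. For $u\ge1$, $f^u$ maps this sheet onto a non-critical $W_\iota^1$. At most $kL$ of these meet the support of $\chi'$. Those which do are comparable in size to the critical disc they meet, and are at distance at least $c\delta_\iota$ from the pole of $\Delta$. So the whole sum has $\|\cdot\|_0$-norm at most $CZ$. Finally, let $\af$ agree with $\alpha$ at $0$ and $f_n^k(0)$ on each sheet. By \eqref{eq:zyg}, both $\alpha_0-\af$ and $\alpha_{p_i}-\af$ are $O(Z)$ on $V_n^0$. Thus $\|X_n-\af+f_n^*\af\|_0\le CZ$, which is \eqref{eq:cone}.

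Apply \eqref{eq:cone} to $X^v$. Since $\|X^v\|_0\le C|X|_v\le C^2|X_n|_v$, the image of $X^v$ at level $n$ has norm $O(|X_n|_v)$. Apply (2) to $X-X^v$. This proves Theorem~\ref{thm:main}(3). \qed

\subsection{Proof of Theorem~\ref{thm:rat}}
By Theorem~\ref{thm:main}(1) it suffices to prove that the rank is $k$ for $n=0$. Write tangent vectors to $\Rat$ as $X=\dot F/F'$, and let $X_0\in T(f)$ be the induced vector. Near a critical point $a$ of $F$ we have $X=\dot v_a/F'+O(1)$, where $v_a=F(a)$. Let $\Lambda_F$ be the closure of the $F$-orbits of our $k$ critical points. Fix three non-critical points $z_1,z_2,z_3\notin\Lambda_F$. The map $X\mapsto(\dot v_a)_a$ is onto, and its kernel consists of the holomorphic vector fields. So the numbers $\dot v_a$ and $X(z_l)$ can be prescribed independently.

Suppose that $e\in H$ satisfies $\langle e,\beta_{X_0}\rangle=0$ for all $X$. By Proposition~\ref{prop:split}, we must show that $e\in(1-f_*)H_0$. Put
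\[
\Phi_m=\frac1m\sum_{u=1}^m\sum_{j<u}f_*^je,\qquad e_m=\frac1m\sum_{u=1}^mf_*^ue .
\]
Then $\Phi_m-f_*\Phi_m=e-e_m$, and $\|e_m\|_1\to0$ by Lemma~\ref{lem:dense}. Hence $\lambda_{X_0}(\Phi_m)\to0$. Also $\Phi_m\to\Phi=\sum_jf_*^je$ on $V\setminus K$.

The differential $\Phi_m$ has finitely many poles, all simple and in $\Lambda$. Let $Q_m$ be the integrable rational quadratic differential which has the polar parts of $(F^j)_*(\Phi_m|V^2_i)$, for all $i$ and $0\le j<p_i$, and whose only other possible poles are $z_1,z_2,z_3$. Put $r_a=\Res_a((Q_m-\Phi_m)/F')$ at our $k$ critical points, and $r_a=\Res_a(Q_m/F')$ at the others. The residue theorem for $Q_mX$ reads
\[
\lambda_{X_0}(\Phi_m)+\sum_ar_a\dot v_a+\sum_lX(z_l)\Res_{z_l}Q_m=0 .
\]
Therefore all the $r_a$ and $\Res_{z_l}Q_m$ tend to $0$. The polar parts of $Q_m-F_*Q_m$ are those of $-e_m$, together with simple poles at the points $v_a$, $z_l$, $F(z_l)$ whose residues tend to $0$. By Cauchy's formula, the polar part of $e_m$ is controlled in $L^1$ by $\|e_m\|_1$. So $\int|Q_m-F_*Q_m|\to0$.

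By \eqref{eq:poin}, $M_n(\Phi_m)$ is bounded. Writing the polar parts as Cauchy integrals over the shells of level $n$, and letting $n\to\infty$, we see that a subsequence of $Q_m$ converges to a differential $Q$ which is holomorphic off $\Lambda_F$. The total cancellation in $F_*Q_m$ tends to $0$, so $|Q|+|F^*Q-Q|=|F^*Q|$. Suppose $Q\ne0$. Then the meromorphic function $Q/F^*Q$ is real valued. It is therefore a constant $t>0$, because $F^{-1}(\Lambda_F)$ does not separate the sphere.

Take a piece of $\Lambda_F$, of some level, containing no critical point. Every point of its image has a second preimage, and this lies outside $\Lambda_F$. The equation $Q=tF^*Q$ shows that $Q$ extends meromorphically across that image, and then across all of $\Lambda_F$. It also shows that the finite set of poles of $Q$ is forward invariant. Since $\Lambda_F$ has no periodic points, $Q$ has no poles, a contradiction.

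So $Q=0$. Then $\Phi=\lim(\Phi_m-Q_m)$ extends holomorphically across $K$. As $\Phi-f_*\Phi=e$, we have $\Phi\in H_0$. \qed

\section{A proof of Theorem~\ref{thm:key}}

Throughout this section the discs are those of $g=f_n$, and we write $P=P_n$ and $M=M_n(\Phi)$. Passing to a limit \emph{at $\iota$} means the following. We take a sequence of towers, levels and indices, and rescale affinely so that $\psi_\iota(0)=0$ and $\delta_\iota=1$. Along a subsequence $g\to G$ in the coordinates of $g$, and $\psi_\iota$ converges to a univalent map $\psi$.

\subsection{A Harnack inequality}
The following lemma prevents $\Phi$ from being much larger near a shell than on it.

\begin{lemma}\label{lem:harnack}
Given $0<\eps\le r<1$, there is $C=C(\eps,r,\mathbf d,\Gamma)$ with the following property. If $h\colon\D\to V\setminus P$ is univalent, $h(\D_\eps)\subset S_\iota$ and $|h'(0)|\ge\eps\delta_\iota$, then
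\[
\sup_{\D_r}|h^*\Phi|\le C(M+\|e\|_1).
\]
\end{lemma}
\begin{proof}
In this proof constants may depend on $\eps$ and $r$. A \emph{branch} of length $|b|\ge0$ is a holomorphic map $b\colon\D\to V$ with $f^{|b|}\circ b=h$. Branches are univalent and avoid $P$. Distinct branches of equal length have disjoint images. The \emph{ancestors} of $b$ are the branches $f^u\circ b$ with $1\le u\le|b|$.

Let $D=\D_{\eps/4}$. We say that $b$ \emph{returns} if $|b|\ge1$ and $b(D)$ meets $h(D)$. A returning branch is \emph{small} if $|b'(0)|\le c_0|h'(0)|$. By the Koebe theorem we can fix $c_0$ so that small branches satisfy $b(\D_r)\subset h(\D_{\eps/2})$.

\smallskip
\noindent\textbf{Claim.} The number of returning branches which are not small is at most some constant $L'$.

Suppose not, and pass to a limit at $\iota$. The branches in question avoid $P_\iota$, so by the Koebe theorem they lie in a compact family of univalent maps. We can therefore choose two of them, $b\ne\tilde b$, with the same limit. Their lengths differ, say $j=|\tilde b|-|b|\ge1$. Then $f^{|b|}\circ\tilde b-h\to0$ locally uniformly. So a branch of $f^{-j}$ tends to the identity near the point $\lim h(0)\in\psi(\Omega)$.

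Continue this branch along a Jordan curve $\gamma\subset\psi(\Omega)$ which passes through that point and surrounds $\psi(K(G))$. By the Koebe theorem the continuations are bounded, so they too tend to the identity. After a full turn we obtain a branch of $f^{-j}$ whose image overlaps the original one, so the two coincide. Thus $f^j$ maps a Jordan curve close to $\gamma$ homeomorphically onto $\gamma$. It maps the interior of that curve, which contains $K_\iota$, conformally into $W_\iota^0$. This forces $f^j(P_\iota)\subset P_\iota$, so $p$ divides $j$. But $f^p$ is not injective on $K_\iota$. The claim is proved.

\smallskip
Consider the branches with no small ancestor. Let $\mathcal T$ consist of those which are small and $\mathcal N$ of the others. The sets $b(D)$, $b\in\mathcal N\cup\mathcal T$, cover each point at most $L'+2$ times. Indeed, suppose that $b_1(D),\dots,b_t(D)$ have a common point, with $|b_1|<\dots<|b_t|$. For $1<j<t$, the ancestors $f^{|b_j|}\circ b_t$ are distinct, return, and are not small.

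We deduce that
\begin{equation}\label{eq:sum}
\sum_{b\in\mathcal N}|b^*\phi(z)|\le C\|\phi\|_1\qquad(\phi\in\A(P),\ z\in\D_r).
\end{equation}
Let $R(\zeta)$ be the distance from $\zeta$ to $P\cup\partial V$, and put $R_b=R(b(z))$. By the Koebe theorem $|b'(z)|\le CR_b$, and $b(D)$ has area comparable to $|b'(z)|^2$ and lies within $CR_b$ of $b(z)$. By subharmonicity, the sum in \eqref{eq:sum} is at most
\[
C\int_V|\phi(\zeta)|\sum_{b\,:\,|b(z)-\zeta|<R_b/2}\frac{\operatorname{area}b(D)}{R_b^2}.
\]
In the inner sum $R_b$ is comparable to $R(\zeta)$, and $b(D)$ lies in the ball of radius $CR(\zeta)$ about $\zeta$. By bounded overlap the inner sum is bounded. This proves \eqref{eq:sum}.

Now iterate the identity $\Phi=e+f_*\Phi$, stopping at small branches. The remainder after $j$ steps is the sum of $b^*\Phi$ over the $b\in\mathcal N$ of length $j$. It tends to $0$ by \eqref{eq:sum}. Hence on $\D_r$
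\[
h^*\Phi=\sum_{b\in\mathcal N}b^*e+\sum_{b\in\mathcal T}b^*\Phi .
\]
The first sum is at most $C\|e\|_1$, by \eqref{eq:sum}. By bounded overlap, the second is at most
\[
C\operatorname{area}h(\D_{\eps/2})\sup_{h(\D_{\eps/2})}|\Phi|\le CM . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}
Suppose that the theorem fails for some $\eta$. Then there is a sequence of towers, levels and differentials with
\[
M=1,\qquad\|e\|_1\le1/\eta,\qquad\int_{\mathcal S_n}(\sigma+|e|)\to0 .
\]
We suppress the index of the sequence and pass to subsequences freely. By Lemma~\ref{lem:geom},
\begin{equation}\label{eq:small}
\sum_\iota\int_{S_\iota}(\sigma+|e|)\to0 .
\end{equation}
Let $A_i$ be the $i$-th sheet of $V_n^1\setminus V_n^4$. These are the critical shells. For non-critical $\iota$ let $S_\iota^*=f^{-1}(S_{\iota+1})\setminus S_\iota$, the union of the shells of the siblings.

\smallskip
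\noindent\emph{Step 1: the limit.} In the coordinates of $g$, we have $g\to G$. Each $A_i$ contains a disc of definite size. So, by Lemma~\ref{lem:harnack}, $\Phi$ converges locally uniformly on $\Omega$ to a holomorphic differential $\phi$. By the definition of $\sigma$,
\begin{equation}\label{eq:balance}
\int_{S_{\iota+1}}|\Phi|=\int_{f^{-1}(S_{\iota+1})}|\Phi|+\int_{S_{\iota+1}}(|e|-\sigma).
\end{equation}
By \eqref{eq:small}, the mass of any shell is at most the mass of the next critical shell plus $o(1)$. Since $M=1$, we get $\phi\not\equiv0$.

\smallskip
\noindent\emph{Step 2: there is no cancellation.} On $g^{-1}(A_{\pi(i)})$ put $Q_j=(\Phi\circ f^j)\,((f^j)')^2$, for $0\le j\le p_i$. The triangle inequality gives
\[
|Q_j|+|Q_{j+1}-Q_j|-|Q_{j+1}|\le(\sigma\circ f^{j+1})\,|(f^{j+1})'|^2 .
\]
Sum over $j$ and use \eqref{eq:small}. We find that the integral of $|Q_0|+|Q_{p_i}-Q_0|-|Q_{p_i}|$ tends to $0$. Hence $|\phi|+|G^*\phi-\phi|=|G^*\phi|$ on an open subset of each sheet, where $G^*\phi=(\phi\circ G)G'^2$. A real valued meromorphic function is constant. So there are $t_i\ge0$ with
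\begin{equation}\label{eq:align}
\phi=t_i\,G^*\phi\qquad\text{on }V_i^1(G)\setminus K(G).
\end{equation}
If $\phi$ vanished on one sheet, it would vanish on all of them. So it vanishes on none, and $t_i>0$.

\smallskip
\noindent\emph{Step 3: $d_it_i=1$ for all $i$.} Sum the identity $\Phi=e+f_*\Phi$ along the discs between two consecutive critical indices. On $V^0_{n,\pi(i)}$ this gives
\begin{equation}\label{eq:inflow}
\Phi-g_*\Phi=\sum_\iota\psi_\iota^*e+\sum_{\iota\text{ non-critical}}\psi_{\iota+1}^*f_*\big(\Phi|\text{siblings of }W^0_\iota\big).
\end{equation}
The siblings contain no point of $P$ and are mapped univalently. So the second sum is holomorphic on the whole disc. The first sum tends to $0$ in $L^1(A_{\pi(i)})$. By \eqref{eq:align}, the left side tends to $(1-d_it_i)\phi$. By the maximum principle, $(1-d_it_i)\phi$ extends holomorphically across $K(G)$ on the sheet $\pi(i)$.

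Suppose that $d_it_i\ne1$ for some $i$. Then $\phi$ extends across $K(G)$ on one sheet, and by \eqref{eq:align} on all of them. Let $N_j$ be the number of its zeros in $K(G)$ on the $j$-th sheet, counted with multiplicity. Equation \eqref{eq:align} gives $N_j=d_jN_{\pi(j)}+2(d_j-1)$. Summing over $j$ gives a contradiction.

\smallskip
\noindent\emph{Step 4: the siblings carry no mass.} Summing \eqref{eq:balance} between two consecutive critical indices gives
\[
\sum_\iota\int_{S^*_\iota}|\Phi|=\int_{A_{\pi(i)}}(|\Phi|-g_*|\Phi|)+o(1).
\]
The integrand on the right tends uniformly to $(1-d_it_i)|\phi|=0$. Therefore
\begin{equation}\label{eq:sib}
\sum_{\iota\text{ non-critical}}\int_{S^*_\iota}|\Phi|\to0 .
\end{equation}
The difference $\Phi-\psi_\iota^*\Phi$ is a partial sum of the right side of \eqref{eq:inflow}. So it tends to $0$ in $L^1$ on the relevant critical shell, uniformly in $\iota$. Since $\phi$ vanishes on no sheet, we conclude:
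\begin{itemize}
\item[$(*)$] if $B\subset S_\iota$ is a disc of radius at least $\eps\delta_\iota$, where $\eps$ is fixed and $\iota$ may vary, then $\liminf\int_B|\Phi|>0$.
\end{itemize}

\smallskip
\noindent\emph{Step 5: the smallest disc.} Choose $\iota$ with $\delta_\iota$ minimal, and a point $x\in P_\iota$. Let $B$ be the largest hyperbolic ball in $V$ which is centred at $x$ and disjoint from $P\setminus P_\iota$. Let $\rho$ be its radius. Each sheet contains at least two discs, so $\rho\le C$. In particular the hyperbolic and Euclidean metrics are comparable on $B$. There are two cases.

\emph{Case 1: $\rho/\delta_\iota\to\infty$.} Pass to a limit at $\iota$, so that the sets $B$ exhaust $\C$. Pull $B$ back along the cycle for $p$ steps. Each pullback meets $P$ in only one of the sets $P_\kappa$. So we obtain a proper map $f^p\colon B'\to B$ of degree $d_*=\prod d_i$, under which $K_\iota$ is completely invariant and contains all the critical values.

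Let $B'_R$ be the preimage of $\D_R$. The annulus $B_R'\setminus K_\iota$ has $1/d_*$ times the modulus of $\D_R\setminus K_\iota$. Since $K_\iota$ has definite diameter, $B'_R$ contains any given compact set once $R$ is large. Hence the maps $f^p$ converge to an entire function which is at most $d_*$-to-one. It equals $\psi G^k\psi^{-1}$ near $\psi(K(G))$. So it is a polynomial of degree $d_*$, with connected filled Julia set $\psi(K(G))$.

Transport $\phi$ by $\psi$ and then by the B\"ottcher coordinate. We obtain a non-zero differential $\sum_{j\in\Z}a_jz^{j-2}dz^2$ on an annulus $1<|z|<1+\eps$. By Step 3, pulling it back by $z^{d_*}$ multiplies it by $d_*$. This means that $a_j=0$ unless $d_*$ divides $j$, and that $a_{d_*j}=d_*a_j$. So all the $a_j$ vanish, a contradiction.

\emph{Case 2: $\rho/\delta_\iota$ is bounded.} Now constants may depend on this bound. There is a point $y\in\partial B\cap P_\kappa$ with $\kappa\ne\iota$. We have $\delta_\kappa\ge\delta_\iota$ by minimality. We also have $\delta_\kappa\le C|x-y|$, since $x\notin W^0_\kappa$. So $\delta_\kappa$ is comparable to $\delta=\delta_\iota$.

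We join $\partial W^2_\iota$ to $\partial W_\kappa^2$ by a geodesic arc of length $O(\delta)$ at distance at least $c\delta$ from $P$. If the two curves meet, a common point will do. Otherwise $W^2_\iota$ and $W^2_\kappa$ are disjoint, because neither contains the other's part of $P$. On the geodesic from $x$ to $y$, take the first point of $\partial W_\kappa^2$ and the last point of $\partial W_\iota^2$ before it. The arc between them stays outside $W^2_\iota$, so it is at distance at least $c\delta$ from $P_\iota$. It stays at distance at least $c\delta$ from $y$, hence from $\partial B$, and hence from $P\setminus P_\iota$.

Uniformising a neighbourhood of this arc, we obtain a univalent map $h\colon\D\to V\setminus P$ and two fixed discs $B_1,B_2\Subset\D$ with
\[
h(B_1)\subset W^1_\iota\setminus W^3_\iota,\qquad h(B_2)\subset W^1_\kappa\setminus W^3_\kappa .
\]
Both images have definite size in the charts $\psi_\iota$ and $\psi_\kappa$. We now lift $h$ repeatedly under $f$. The indices $\iota-1$ and $\kappa-1$ belong to the same sheet, so at most one of them is critical.
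\begin{itemize}
\item If neither is critical, take the lift which sends $B_1$ into $W^1_{\iota-1}$. If it sends $B_2$ into a sibling of $W^1_{\kappa-1}$, stop. Otherwise it sends $B_2$ into $W^1_{\kappa-1}$, and we repeat.
\item If one is critical, say $\iota-1$, take a lift which sends $B_2$ into a sibling of $W^1_{\kappa-1}$, and stop. This lift sends $B_1$ into $W^2_{\iota-1}\setminus W^4_{\iota-1}\subset S_{\iota-1}$.
\end{itemize}
The process stops within $p$ steps. It produces a univalent map $\tilde h\colon\D\to V\setminus P$ which sends one of the two discs, say $B_1$, onto a subset of definite size of a shell, and sends $B_2$ into some $S^*_{\kappa'}$.

Apply Lemma~\ref{lem:harnack}, after an automorphism of $\D$ centring $B_1$. It shows that the differentials $\tilde h^*\Phi$ form a normal family on $\D$. By \eqref{eq:sib} they tend to $0$ on $B_2$, and therefore on $B_1$. This contradicts $(*)$, and the proof is complete. \qed

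\section{The real case}\label{sec:real}

Let $F$ be a real analytic interval map which is infinitely renormalisable at a critical point. Suppose that the resulting solenoid $\Lambda$ contains $k$ critical points, of even orders $d_1,\dots,d_k$. Number the levels of renormalisation by increasing period.

We use the complex bounds of Shen \cite{Sh} and Clark, van Strien and Trejo \cite[Theorem 1.1 and the remarks following it]{CST}. At every sufficiently deep level, the return map to the periodic interval extends to a real-symmetric polynomial-like map, obtained by pulling back along the cycle of intervals. Its modulus is bounded below in terms of $\mathbf d$ only. Cutting the return map at the critical intervals and shrinking the domains, we get bounded renormalisations of type $\mathbf d$, with $\Gamma=\Gamma(\mathbf d)$.

\begin{theorem}\label{thm:real}
The deep renormalisations of $F$ contain a tower whose consecutive levels differ by a bounded amount. This bound, and the constants in Theorem~\ref{thm:main}, depend only on $\mathbf d$.
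\end{theorem}
\begin{proof}
By Lemma~\ref{lem:tower} it suffices to show that, of any two consecutive deep levels, one is unbranched once $V^0$ is replaced by $V^{2k}$. It is enough to check this on the critical discs.

Let $g$ be a level of period $p$. Work on one sheet, with $R=F^p=g^k$ and $J=K(g)\cap\R$. The intervals $K_\iota\cap\R$ have disjoint interiors. Each is mapped into itself by $R$, and both of its endpoints go to one of its endpoints. Suppose that one of them, $J'\ne J$, meets $V^{2k}$. Its endpoint $z$ nearest to $J$ lies in $V^{2k}$, so $R(z)\in V^k$. If $R(z)\ne z$, then $J'$ is an invariant subset of $V^k$, so $J'\subset J$, which is false. So $z$ is a fixed point of $R$, and hence a common endpoint of $J$ and $J'$. The iterate of $F$ taking $J$ into $J'$ then fixes $z$ and interchanges the two intervals. Thus the previous level has period $p/2$.

Suppose moreover that the next level has period $2p$, and that $y\in\Lambda\cap J'\cap V^{2k}$. On $J'\cap V^k$ the map $R$ is increasing and moves points away from $z$. So $R(y)$ lies strictly between $y$ and $R^2(y)$. But $y$ and $R^2(y)$ lie in one interval of the next level, and $R(y)$ lies in another, a contradiction.

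So a level can fail to be unbranched only if its period is twice the previous one and the next period is not twice its own. This cannot happen at two consecutive levels.
\end{proof}

The same proof applies to two-sided sequences of real renormalisations with uniform complex bounds, such as the orbits in the horseshoe of \cite{Wa}. By Corollary~\ref{cor:hyp}, these are uniformly hyperbolic, for arbitrary combinatorics.

\end{document}
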